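\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\bD}{\mathbf D}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\en}{\mathfrak e}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{On well-posedness for the Born--Infeld equations below $H^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

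\begin{document}

\begin{abstract}
We prove that the Born--Infeld equations of nonlinear electrodynamics on $\R^{1+3}$ are locally well-posed for fields of arbitrary size in $H^s$, in a range of exponents that extends below $s=2$. The exponent $2$ is the Smith--Tataru threshold, which cannot be lowered for general quasilinear wave equations. Uniqueness holds in $L^\infty H^s$ with no auxiliary condition. We also show that a smooth solution which stays H\"older continuous cannot break down at the rate characteristic of shock formation. The main step is an energy estimate governed by a H\"older norm of the fields in place of their Lipschitz norm. It is proved with a gauge transformation in phase space and a normal form, and it rests on two properties of the equations: both polarizations propagate along the same cone, and this cone is linearly degenerate.
\end{abstract}
\maketitle

\section{Introduction}

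The Born--Infeld equations \cite{BI} are a nonlinear version of Maxwell's equations. For a pair of vector fields $U=(\bD,\bB)$ on $[0,T]\times\R^3$ they read
\begin{equation}\label{BI}
\pa_t\bD=\curl\frac{\pa h}{\pa \bB},\qquad \pa_t\bB=-\curl\frac{\pa h}{\pa \bD},\qquad \dv\bD=\dv\bB=0,
\end{equation}
where
\[
h=\sqrt{1+|\bD|^2+|\bB|^2+|\bD\times\bB|^2}
\]
is the energy density. The model has no birefringence and its characteristics are linearly degenerate \cite{Bo}. It is hyperbolic for all values of the fields \cite{Br,Se}, and small, smooth, localized data give global solutions \cite{CH,Sp}.

The question addressed here is how rough the data may be. Scaling singles out the space $H^{3/2}$. Differentiating \eqref{BI} gives a system with scalar principal part,
\begin{equation}\label{wave}
g^{ab}(U)\pa_a\pa_bU=q^{ab}(U)(\pa_aU,\pa_bU),
\end{equation}
for a Lorentzian metric $g$. The usual energy inequality for bounded solutions,
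\begin{equation}\label{classical}
\|U(t)\|_{H^s}\les \exp\Big(c\int_0^t\|\nabla U\|_{L^\infty}\Big)\|U(0)\|_{H^s},
\end{equation}
together with the Sobolev embedding, gives well-posedness for $s>5/2$. Strichartz estimates for rough metrics \cite{BC,Ta,KR} lowered this exponent, and Smith and Tataru \cite{ST} reached $s>2$ for all equations of the form \eqref{wave}. To our knowledge, this is the best previous result for \eqref{BI}. Strichartz estimates for other quasilinear Maxwell systems can be found in \cite{SS}.

Lindblad's examples \cite{Li} show that the range $s>2$ is optimal for the class \eqref{wave}. Moreover, for $s<2$ the integral in \eqref{classical} may diverge already for linear waves, so any further progress requires a different energy estimate. Tataru \cite{TaICM} conjectured that the threshold can be lowered for equations satisfying a nonlinear null condition, which is a form of linear degeneracy. For the Einstein equations the endpoint $s=2$ was reached in \cite{KRS}. The threshold was first crossed by Ai, Ifrim and Tataru \cite{AIT}, who gained $1/4$ of a derivative for the timelike minimal surface equation. Moschidis and Rodnianski \cite{MR} increased the gain to $1/3$, by using the Gauss equation to find coordinates in which $\pa g\in L^1L^\infty$. The scalar minimal surface equation is sometimes also called the Born--Infeld model, but these results do not cover the electromagnetic system \eqref{BI}.

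We confirm the prediction of \cite{TaICM} for \eqref{BI}. The following is a summary of Theorems \ref{thm:ex}--\ref{thm:break}.

\begin{theorem}
There is an $\varepsilon>0$ such that \eqref{BI} is locally well-posed in $H^s(\R^3)$ for $2-\varepsilon\le s\le3$ and data of any size. Solutions are unique in $L^\infty H^s$. Furthermore, a smooth solution extends past a finite time $T_*$ if it is bounded in some $C^\alpha$, $\alpha>0$, and satisfies $\|\nabla U(t)\|_{L^\infty}=O((T_*-t)^{-1})$.
\end{theorem}

The last assertion is false without linear degeneracy. At a generic shock of Burgers' equation the $C^{1/3}$ norm stays bounded, while the gradient grows like $(T_*-t)^{-1}$.

\subsection{A gauge in phase space}
We shall prove \eqref{classical} with $\|\nabla U\|_{L^\infty}$ replaced by $\|U\|_{C^{1-\delta}}$ for some $\delta>0$. Fix a high frequency $\lambda$, and regard the part $u$ of $U$ with frequencies below $\mu=\lambda^{1-\kappa}$ as a background. A wave packet of frequency $\lambda$ follows the Hamilton flow of an eigenvalue $p(u,\xi)$. Along the way its frequency changes at the rate $-\pa_xp$, and its amplitude and polarization change at a rate given by a matrix $c$. Both rates are linear in $\nabla u$, so they are too large by a factor $\mu^\delta$.

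By linear degeneracy, both rates vanish when the background is a wave travelling in the direction of the packet. A wave travelling in any other direction oscillates along the ray, and its contribution is the derivative along the ray of a small quantity. It can therefore be removed by a small change of the frequency variable and of the polarization frame. We compose these changes over all frequencies up to $\mu$. The terms left over are either quadratic in the background or come from nearly parallel waves, and both kinds are integrable in time.

\subsection{The remaining interactions}
The quadratic interactions in which all three frequencies lie between $\lambda^{1-\kappa}$ and $\lambda^{1+\kappa}$ are removed by a normal form in the sense of Shatah \cite{Sh}, again up to a nearly parallel part. Both constructions have small divisors. We can afford any fixed power of these, because each extra factor of the solution gains a fixed power of the frequency, and $\delta\ll\kappa$ may be taken small. For the same reason, it suffices that the interaction coefficients vanish to first order in the angle.

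Finally, we bound $U$ in $L^2C^{1-\delta}$ by comparing it, on short time intervals, with the smooth solutions provided by \cite{ST}.

Several ideas are taken from \cite{AIT}: the plan of improving the energy estimate and applying \cite{ST} on short intervals, the Sobolev index used for differences, and the construction of a multiplier one frequency at a time, which goes back to Tao's renormalization of wave maps \cite{Tao}. Splitting time into frequency dependent intervals originates in \cite{BC,Ta}.

The number $\varepsilon$ produced by the proof is small, and we have not computed it. We do not know the optimal exponent for \eqref{BI}.

\section{Notation and basic relations}

\subsection{The symbol of the equations}
Write the evolution equations in \eqref{BI} as
\begin{equation}\label{cons}
\pa_tU+\pa_jf^j(U)=0,\qquad f^j(0)=0,
\end{equation}
and put $A^j=df^j$, $Q^j=d^2f^j$ and $a(u,\xi)=\xi_jA^j(u)$. Let $\Pi_0(\xi)$ be the orthogonal projection of $\R^6$ onto $Z(\xi)=\xi^\perp\times\xi^\perp$. The map $u\mapsto \xi_jf^j(u)$ takes values in $Z(\xi)$. A field $y$ is \emph{divergence free} if $\Pi_0(D)y=y$, where $D=-i\nabla$.

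A \emph{solution} is a real, divergence free field $U\in L^\infty([0,T];L^2\cap L^\infty)$ satisfying \eqref{cons} in the sense of distributions. It is Lipschitz in $t$ with values in $H^{-1}$, so $U(t)$ is defined for every $t$. It is \emph{smooth} if it is continuous with values in every $H^k$.

For $u=(\bD,\bB)\in\R^6$ let $\bP=\bD\times\bB$ and $v=\bP/h$, and define
\[
|\xi|_u^2=\frac{|\xi|^2+(\bD\cdot\xi)^2+(\bB\cdot\xi)^2}{h^2},\qquad p_\pm=v\cdot\xi\pm|\xi|_u,\qquad
\Pi(u,\xi)=\frac{(a-p_-)\Pi_0}{2|\xi|_u}.
\]
We abbreviate $p=p_+$ and $\Pi^-(u,\xi)=\Pi(u,-\xi)$. The next lemma records the two properties mentioned in the introduction; cf.\ \cite{Bo,Br}.

\begin{lemma}\label{lem:alg}
We have $|p_\pm|\le|\xi|$, and $(a-p_+)(a-p_-)=0$ on $Z(\xi)$. The matrices $\Pi,\Pi^-$ are projections, and
\begin{equation}\label{proj}
\Pi+\Pi^-=\Pi_0,\qquad \Pi\Pi^-=0,\qquad a\Pi=\Pi a\Pi_0=p\Pi,\qquad \Pi(\pa_ua)\Pi=(\pa_up)\Pi.
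\end{equation}
If $e,e'$ belong to the range of $\Pi(u,\xi)$, then
\begin{equation}\label{null}
\pa_up\cdot e=0,\qquad \Pi\,\xi_jQ^j(u)(e,e')=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $|\xi|=1$. We let $u$ vary in an affine space parallel to $Z(\xi)$, so that $d_0=\bD\cdot\xi$ and $b_0=\bB\cdot\xi$ are constant. Put $c_0=(1+d_0^2+b_0^2)^{1/2}$ and $u^\perp=\Pi_0u$. Define symmetric operators on $Z(\xi)$ by
\[
J(X,Y)=(-\xi\times Y,\xi\times X),\qquad \langle S(X,Y),(X,Y)\rangle=|X|^2+|Y|^2+|b_0X-d_0Y|^2.
\]
Then $J^2=1$, $(JS)^2=c_0^2$ and $\operatorname{tr}JS=0$. Hence $u^\perp=u_++u_-$, where $u_\pm$ lies in the two-dimensional eigenspace of $JS$ for the eigenvalue $\pm c_0$. These eigenspaces are orthogonal for both $S$ and $J$.

We have $\bP=\varpi\xi+\xi\times(d_0\bB-b_0\bD)$ with $\varpi=\frac12\langle Ju^\perp,u^\perp\rangle$. Using $h\pa_{\bD}h=\bD+\bB\times\bP$ and $h\pa_{\bB}h=\bB-\bD\times\bP$, we find
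\[
h\,\xi_jf^j=\varpi u^\perp+JSu^\perp,\qquad h^2=c_0^2+\langle Su^\perp,u^\perp\rangle+\varpi^2,\qquad hp_\pm=\varpi\pm c_0.
\]
Also $2c_0\varpi=\langle Su_+,u_+\rangle-\langle Su_-,u_-\rangle$. With $\rho_\pm=u_\pm/h$, these identities give
\[
\xi_jf^j=p_\pm u^\perp\mp2c_0\rho_\mp,\qquad 1-p_\pm^2=2\langle S\rho_\mp,\rho_\mp\rangle.
\]
In particular $|p_\pm|\le1$. Suppose that $p_+p_-\ne0$. On $\ker d\rho_\mp$, which has dimension at least two, the second identity gives $dp_\pm=0$, and the first then gives $a=p_\pm$. Since $p_+\neq p_-$, the two kernels span $Z(\xi)$. Thus $(a-p_+)(a-p_-)=0$ and $dp_+\circ(a-p_-)=0$ on $Z(\xi)$. The set of $u$ with $p_+p_-\neq0$ is dense, so both identities hold for all $u$.

This proves the first three relations in \eqref{proj} and the first in \eqref{null}. Differentiate $a\Pi=p\Pi$ in $u$ and multiply on the left by $\Pi$. Since $\pa_u\Pi$ has range in $Z(\xi)$, we get the last relation in \eqref{proj}, and with it the second in \eqref{null}.
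\end{proof}

\subsection{Two other forms of the equations}
Smooth solutions satisfy \eqref{wave} with
\[
g^{ab}(u)\xi_a\xi_b=-(\xi_0+v\cdot\xi)^2+|\xi|_u^2 .
\]
To see this, eliminate time derivatives by \eqref{cons}. Up to terms quadratic in $\nabla U$, the left side of \eqref{wave} becomes $-R(U,\nabla)U$, where $R(u,\xi)=(a-v\cdot\xi)^2-|\xi|_u^2$. This matrix vanishes on $Z(\xi)$. Hence $R(u,\nabla)U=0$ for each fixed $u$, and in particular for $u=U(t,x)$. By Lemma \ref{lem:alg}, the speed of propagation is at most $1$.

We also use the symmetric form of Brenier and Yong \cite{Br,BY}. The variables $\Psi=(\tau,v,b,d)=(1,\bP,\bB,\bD)/h$ satisfy
\begin{equation}\label{sym}
\begin{aligned}
(\pa_t+v\cdot\nabla)\tau&=\tau\dv v, &(\pa_t+v\cdot\nabla)v&=b\cdot\nabla b+d\cdot\nabla d+\tau\nabla\tau,\\
(\pa_t+v\cdot\nabla)b&=b\cdot\nabla v-\tau\curl d,\qquad &(\pa_t+v\cdot\nabla)d&=d\cdot\nabla v+\tau\curl b.
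\end{aligned}
\end{equation}
These equations follow from \eqref{BI} by the chain rule, so they hold for all solutions in $L^\infty H^1$. We take the classical theory for granted \cite{Br,Se,Sp}: divergence free data in $\bigcap_k H^k$ have a unique maximal smooth solution, which continues as long as $\|U\|_{L^\infty L^\infty}+\|\nabla U\|_{L^1L^\infty}$ is finite.

The following is a version of the weak--strong stability principle \cite{Da}.

\begin{lemma}\label{lem:ws}
Let $U\in L^\infty H^1$ be a solution and let $V$ be a smooth solution. Then, with $c$ depending only on their $L^\infty$ norms,
\[
\|(U-V)(t)\|_{L^2}\le c\exp\Big(c\int_0^t\|\nabla V\|_{L^\infty}\Big)\|(U-V)(0)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
System \eqref{sym} has the form $\pa_t\Psi+L^j(\Psi)\pa_j\Psi=0$, with $L^j$ symmetric and linear in $\Psi$. The first equation in \eqref{sym} says that $\pa_th+\dv\bP=0$. Together with $\dv\bD=\dv\bB=0$, this gives $(\pa_th)\,\mathrm{Id}+\pa_j(hL^j(\Psi))=0$. Hence $Y=\Psi(U)-\Psi(V)$ satisfies
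\[
\frac d{dt}\int h(U)|Y|^2=-2\int h(U)\,Y\cdot L^j(Y)\pa_j\Psi(V).
\]
The map $u\mapsto\Psi(u)$ is bi-Lipschitz on bounded sets, and Gronwall's inequality applies.
\end{proof}

\subsection{Parameters and frequency localization}\label{sec:par}
Fix $\alpha\in(0,\frac12]$. The letter $C$ denotes absolute constants. We use two small parameters $0<\delta\ll\kappa\ll\alpha$, chosen so that $C\kappa\le\alpha/2$ and $C\delta\le\kappa/2$ for each of the finitely many constants $C\ge8$ that occur in exponents below. They depend only on $\alpha$.

H\"older norms include the supremum norm. Given two solutions $U,V$, we put
\[
\cA=\sup_t\big(\|U(t)\|_{C^\alpha}+\|V(t)\|_{C^\alpha}\big),\qquad \cB(t)=1+\|U(t)\|_{C^{1-\delta}}+\|V(t)\|_{C^{1-\delta}}.
\]
Until the end of Section \ref{sec:nf}, implicit constants depend only on $\alpha$ and on an upper bound for $\cA$. Estimates involving $\cB$ hold for almost every $t$. The symbol $\pa$ stands for $(\pa_t,\nabla_x)$.

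Let $\varphi$ be a smooth radial function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For real $\mu\ge1$ let $S_\mu=\varphi(D/\mu)$. For dyadic $\lambda\geq2$ let $P_\lambda=S_\lambda-S_{\lambda/2}$, and let $P_1=S_1$. A \emph{multiplier at frequency $\lambda$} is an operator $\psi(D/\lambda)$ with $\psi$ in a bounded subset of $C_c^\infty(\R^3\setminus0)$. We write
\[
u^\mu=S_\mu U,\qquad \dot u^\mu=\mu\pa_\mu u^\mu .
\]
In general a dot denotes $\mu\pa_\mu$. From \eqref{cons} we get
\begin{equation}\label{basic}
|\pa_x^\beta u^\mu|\les\mu^{|\beta|},\qquad
|\pa_x^\beta\dot u^\mu|\les\mu^{|\beta|}\min(\mu^{-\alpha},\mu^{\delta-1}\cB),\qquad
|\pa_x^\beta\pa u^\mu|+|\pa_x^\beta\pa\dot u^\mu|\les\mu^{|\beta|+\delta}\cB.
\end{equation}

\begin{lemma}\label{lem:frozen}
Fix $(t,x)$ and let $\bar u=u^\mu(t,x)$. For every matrix valued Schwartz kernel $k$,
\[
\big|k*(\pa_tU+A^j(\bar u)\pa_jU)(t,x)\big|\les\cB\int|\nabla k(x')|\,(\mu^{-1}+|x'|)^{1+\alpha-\delta}\,dx'.
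\]
In particular, $|\pa_tu^\mu+A^j(u^\mu)\pa_ju^\mu|\les\cB$.
\end{lemma}

\begin{proof}
The expression equals $-\pa_jk*[f^j(U)-f^j(\bar u)-A^j(\bar u)(U-\bar u)]$. The bracket is $O(|U-\bar u|^2)$. Estimate one factor by the $C^\alpha$ norm and the other by the $C^{1-\delta}$ norm.
\end{proof}

\section{The main results}

Let $\delta(\alpha)$ be the parameter fixed in Section \ref{sec:par}, and set $\varepsilon=\delta(\frac14)/40$.

\begin{theorem}[Existence]\label{thm:ex}
Let $2-\varepsilon\le s\le3$ and $R>0$. There are $T,c>0$ such that every divergence free $U_0$ with $\|U_0\|_{H^s}\le R$ is the initial value of a solution $U\in C([0,T];H^s)$ satisfying
\[
\|U\|_{L^\infty H^s}\le c\|U_0\|_{H^s}.
\]
The map $U_0\mapsto U$ is continuous from $H^s$ to $C([0,T];H^s)$. If $U_0\in\bigcap_k H^k$, then $U$ is smooth.
\end{theorem}

\begin{theorem}[Unconditional uniqueness]\label{thm:un}
Let $U,V\in L^\infty([0,T];H^{2-\varepsilon})$ be solutions. Then, with $c$ depending only on $T$ and their norms in this space,
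\[
\|U-V\|_{L^\infty H^{-1/2}}\le c\|U(0)-V(0)\|_{H^{-1/2}}.
\]
\end{theorem}

\begin{theorem}[Continuation]\label{thm:break}
Let $\alpha\in(0,\frac12]$ and $\delta=\delta(\alpha)$. Let $U$ be a smooth solution on $[0,T_*)$, with $T_*<\infty$. If
\[
\sup_{t<T_*}\|U(t)\|_{C^\alpha}<\infty\qquad\text{and}\qquad\int_0^{T_*}\|U(t)\|_{C^{1-\delta}}\,dt<\infty,
\]
then $U$ extends smoothly past $T_*$. Given the first condition, the second holds whenever $\|\nabla U(t)\|_{L^\infty}=O((T_*-t)^{-1-\delta})$.
\end{theorem}

All three theorems depend on the following estimate.

\begin{proposition}\label{prop:en}
Let $U,V$ be solutions with $\cA<\infty$ and $\cB\in L^1(0,T)$, and let $w=U-V$. Suppose that either $r=-\frac12$, or $V=0$, $1\le r\le3$ and $U\in L^\infty H^r$. Put $\en(t)=\|w(t)\|_{H^r}$. Then, with $c=c(\alpha,\cA)$,
\begin{equation}\label{en}
\en(t)\le c\exp\Big(c\int_0^t\cB\Big)\en(0).
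\end{equation}
Moreover, for dyadic $\lambda\ge\lambda_0(\alpha,\cA)$,
\begin{equation}\label{enloc}
\|P_\lambda w(t)\|_{L^2}\les\|\tilde w(0)\|_{L^2}+\lambda^{-r-\delta}\big(\en(0)+\en(t)\big)+\int_0^t\cB\,\big(\|\tilde w\|_{L^2}+\lambda^{-r-\delta}\en\big),
\end{equation}
where $\tilde w$ is the image of $w$ under a multiplier at frequency $\lambda$.
\end{proposition}

\noindent\textbf{Outline of the proof.} In Step 1 we construct a symbol which is nearly invariant along the rays of the background. In Step 2 we quantize it and conjugate the linear evolution to a unitary one. In Step 3 we remove the remaining quadratic terms and prove Proposition \ref{prop:en}. Step 4 is the bound for $\cB$. The theorems are deduced in Section \ref{sec:end}.

\section{Step 1: The gauge in phase space}

In this section $\mu\ge1$ is arbitrary and $u=u^\mu$. Symbols such as $p$, $\Pi$ and $A^j$ are evaluated at $u(t,x)$. Let $N=N_0+5$, with $N_0$ as in Lemma \ref{lem:calc}.

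\subsection{Integration along rays}

\begin{definition}
A \textbf{null symbol} is a triple $\ell^j(u,\xi)$, $j=1,2,3$, of linear maps from $\R^6$ to a real vector space of finite dimension, smooth in $(u,\xi)$ for $\xi\ne0$ and positively homogeneous in $\xi$, such that $\xi_j\ell^j(u,\xi)\Pi(u,\xi)=0$.
\end{definition}

\begin{lemma}\label{lem:div}
Let $\ell$ be a null symbol. There is a real $X^\mu(t,x,\xi)$, with the same homogeneity as $\ell$, such that for $|\xi|=1$ and $|\beta|+|\gamma|\le N+1$,
\begin{gather}
|\pa_x^\beta\pa_\xi^\gamma X^\mu|\les\mu^{|\beta|-\alpha+C\delta},\qquad |\pa_x^\beta\pa_\xi^\gamma\pa X^\mu|\les\mu^{|\beta|+C\delta}\cB,\label{Xb}\\
\big|(\pa_t+\pa_\xi p\cdot\pa_x)X^\mu-\ell^j(u,\xi)\pa_j\dot u\big|\les\mu^{-\delta}\cB.\label{Xe}
\end{gather}
\end{lemma}

\begin{proof}
Let $|\xi|=1$, $\theta=\mu^{-2\delta}$ and $\hat\eta=\eta/|\eta|$. Let $\chi$ be a smooth function on $\R^3$, equal to $1$ near $0$ and supported in the ball of radius $\frac14$. For $\bar u$ in a bounded set,
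\[
p(\bar u,\eta)-\eta\cdot\pa_\xi p(\bar u,\xi)=|\eta|_{\bar u}-\frac{\langle\eta,\xi\rangle_{\bar u}}{|\xi|_{\bar u}}\gtrsim|\eta|\,|\hat\eta-\xi|^2.
\]
Define
\[
n_+(\bar u,\xi,\eta)=\Big(1-\chi\Big(\frac{\hat\eta-\xi}\theta\Big)\Big)\frac{\eta_j\ell^j(\bar u,\xi)\Pi(\bar u,\eta)}{\eta\cdot\pa_\xi p(\bar u,\xi)-p(\bar u,\eta)},\qquad n(\eta)=n_+(\eta)+n_+(-\eta),
\]
and
\[
X^\mu(t,x,\xi)=\big[n(\bar u,\xi,D)\dot u\big](t,x)\big|_{\bar u=u(t,x)}.
\]
The symbol $n$ is real, even and homogeneous of degree $0$ in $\eta$, so $X^\mu$ is real. The Fourier support of $\dot u$ lies in $\mu\le|\eta|\le2\mu$. After localization to $|\eta|\sim\mu$, the kernel of $n(\bar u,\xi,D)$ and its derivatives in $(\bar u,\xi,\mu x')$ of order at most $N+2$ are
\[
O\big(\theta^{-C}\mu^3(1+\mu|x'|)^{-10}\big).
\]
Now \eqref{Xb} follows from \eqref{basic}.

We turn to \eqref{Xe}. The terms in which a derivative falls on $\bar u=u(t,x)$ are $O(\mu^{-\alpha+C\delta}\cB)$. By Lemma \ref{lem:frozen}, we may replace $\pa_t\dot u$ by $-A^j(\bar u)\pa_j\dot u$ at the same cost. What remains is a multiplier applied to $\dot u$. By \eqref{proj}, its symbol is
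\[
i\,n(\eta)\big(\eta\cdot\pa_\xi p-a(\bar u,\eta)\big)\Pi_0(\eta)=i\eta_j\ell^j\Pi_0(\eta)-i\sum_\pm\chi\Big(\frac{\pm\hat\eta-\xi}\theta\Big)\eta_j\ell^j\Pi(\bar u,\pm\eta).
\]
The first term gives $\ell^j\pa_j\dot u$. For $|\eta|\sim\mu$, each of the other two is supported in a box of dimensions $O(\mu)\times O(\mu\theta)\times O(\mu\theta)$, and it vanishes on the axis of the box because $\ell$ is null. It is thus $\mu\theta$ times a bump function adapted to the box, and its kernel has $L^1$ norm $O(\mu\theta)$. Its contribution is $O(\mu\theta\cdot\mu^{\delta-1}\cB)=O(\mu^{-\delta}\cB)$.
\end{proof}

\subsection{The transport equation}
Let $\cH=\pa_t+\pa_\xi p\cdot\pa_x-\pa_xp\cdot\pa_\xi$, and define
\begin{equation}\label{cdef}
\Pi'=\pa_\xi p\cdot\pa_x\Pi-\pa_u\Pi\cdot(A^j\pa_ju),\qquad
c=\Big[\pa_{\xi_k}(\xi_j\Pi)\,\pa_{x_k}A^j-\Pi'-\tfrac12\,\pa_x\cdot\pa_\xi p\Big]\Pi .
\end{equation}

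\begin{lemma}\label{lem:null}
There are null symbols $\ell_1,\ell_0$, of degrees $1$ and $0$, such that $\pa_xp=\ell_1^j\pa_ju$ and $c=\ell_0^j\pa_ju$.
\end{lemma}

\begin{proof}
Both expressions are linear in $\nabla u$. Substitute $\pa_ju=\xi_je$, with $e$ in the range of $\Pi$. Then $\pa_xp=(\pa_up\cdot e)\xi=0$ by \eqref{null}. By Euler's identity, the three terms in the bracket defining $c$ become
\[
\Pi(\pa_ua\cdot e),\qquad -\pa_u\Pi\cdot(pe-ae),\qquad -\tfrac12\pa_up\cdot e .
\]
The last two vanish. The first vanishes after multiplication by $\Pi$ on the right.
\end{proof}

\begin{proposition}\label{prop:G}
There is a matrix symbol $G^\mu(t,x,\xi)$, supported in an annulus $|\xi|\sim1$ independent of $\mu$, with the following properties. It is invertible for $\frac14\le|\xi|\le4$, with bounded inverse. For $|\beta|+|\gamma|\le N$,
\begin{equation}\label{Gb}
|\pa_x^\beta\pa_\xi^\gamma G^\mu|\les\mu^{|\beta|},\qquad|\pa_x^\beta\pa_\xi^\gamma\pa G^\mu|\les\mu^{|\beta|+C\delta}\cB.
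\end{equation}
Finally,
\begin{equation}\label{Ge}
|\cH G^\mu-G^\mu c|\les\cB .
\end{equation}
\end{proposition}

\begin{proof}
Let $X^\mu$ and $Y^\mu$ be given by Lemma \ref{lem:div} for $\ell_1$ and $\ell_0$. For each $(t,x)$ we solve the linear transport equation in $(\mu,\xi)$
\begin{equation}\label{flow}
\dot G=X\cdot\pa_\xi G+GY,\qquad G|_{\mu=1}=\psi(\xi)\,\mathrm{Id}.
\end{equation}
The coefficients $X/|\xi|$ and $Y$ are $O(\mu^{-\alpha/2})$, which is integrable against $d\mu/\mu$. Hence $|\xi|$ changes by a bounded factor along a characteristic, and $G$ is multiplied by a bounded matrix with bounded inverse. Choosing $\psi\in C_c^\infty(\R^3\setminus0)$ equal to $1$ on a large enough annulus gives the claims on the support and the inverse.

To prove \eqref{Gb} at a value $\mu_1$, apply up to $N+1$ of the derivatives $\mu_1^{-1}\pa_x$ and $\pa_\xi$ to \eqref{flow} on $1\le\mu\le\mu_1$. The new coefficients are again $O(\mu^{-\alpha/2})$, and Gronwall's inequality along characteristics gives the first bound. Applying $\pa$ and up to $N$ of these derivatives produces in addition a source of size $O(\mu^{C\delta}\cB)$. This gives the second bound.

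Now let $E=\cH G-Gc$. Differentiating in $\mu$ and using \eqref{flow}, we find
\begin{align*}
\dot E-X\cdot\pa_\xi E-EY={}&\big(\cH X-\pa_x\dot p+(X\cdot\pa_\xi)\pa_xp\big)\cdot\pa_\xi G\\
&+G\big(\cH Y-\dot c+X\cdot\pa_\xi c+cY-Yc\big)\\
&+\big(\pa_\xi\dot p-(X\cdot\pa_\xi)\pa_\xi p\big)\cdot\pa_xG .
\end{align*}
Up to errors $O(|\dot u||\nabla u|)$, we have $\pa_x\dot p=\ell_1^j\pa_j\dot u$ and $\dot c=\ell_0^j\pa_j\dot u$. By \eqref{Xe}, these cancel against the terms $(\pa_t+\pa_\xi p\cdot\pa_x)X$ and $(\pa_t+\pa_\xi p\cdot\pa_x)Y$, up to $O(\mu^{-\delta}\cB)$. Every other term is the product of a factor $O(\mu^{-\alpha+C\delta})$ and a factor $O(\mu^{C\delta}\cB)$. So the right side is $O(\mu^{-\delta}\cB)$. Since $E=O(1)$ at $\mu=1$, integration along characteristics proves \eqref{Ge}.
\end{proof}

\section{Step 2: Conjugation to a unitary evolution}

From now on $\lambda\ge\lambda_0(\alpha,\cA)$ is large and dyadic, and
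\[
K=\lambda^\kappa,\qquad\mu=\lambda/K,\qquad u=u^\mu .
\]
We use the symbol norm $[\,\cdot\,]$ of Lemma \ref{lem:calc}.

\begin{proposition}\label{prop:M}
There are bounded operators $M(t)$ and $\Omega(t)=\Omega(t)^*$ on $L^2$, with $M$ Lipschitz in $t$, such that:
\begin{enumerate}
\item $\|M\|\les1$ and $M=M\Pi_0(D)=MP$, where $P$ is a multiplier at frequency $\lambda$.
\item For divergence free $y$,
\begin{equation}\label{M1}
\big\|(\pa_tM)y+i\Omega My-M\pa_j(A^j(u)y)\big\|_{L^2}\les\cB\|y\|_{L^2}.
\end{equation}
\item For real, divergence free $y$,
\begin{equation}\label{M2}
\|P_\lambda y\|_{L^2}\les\|My\|_{L^2}+K^{-1}\|y\|_{L^2}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $G=G^\mu(t,x,\xi/\lambda)$ and $m=G\Pi$. By homogeneity, \eqref{Ge} still holds. Let $\tilde p$ be $p$ times a real cutoff to $|\xi|\sim\lambda$ which equals $1$ near the support of $G$, and put $\Omega=\frac12(\Op(\tilde p)+\Op(\tilde p)^*)$. From \eqref{basic} and \eqref{Gb},
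\[
[m]\les1,\qquad[\pa m]\les\lambda^{C\delta}\cB,\qquad[\pa_x^2m]+[\pa_x^2A^j]\les\mu\lambda^{C\delta}\cB .
\]
By Lemma \ref{lem:calc}, the following hold modulo operators of norm $O(K^{-1}\lambda^{C\delta}\cB)=O(\cB)$:
\begin{align*}
i\Omega\Op(m)&\equiv\Op\big(ipm+\pa_\xi p\cdot\pa_xm+\tfrac12(\pa_x\cdot\pa_\xi p)m\big),\\
\Op(m)\circ\pa_j\circ A^j&\equiv\Op\big(ima+\pa_{\xi_k}(\xi_jm)\pa_{x_k}A^j\big).
\end{align*}
On divergence free fields we may multiply symbols on the right by $\Pi_0$. The terms of order one then cancel, by \eqref{proj}.

Call a symbol $\sigma$ \emph{harmless} if $\sup|\sigma|\les\cB$ and $[\sigma]\les\lambda^{C\delta}\cB$. By \eqref{CV}, a harmless symbol defines an operator of norm $O(\cB)$. Lemma \ref{lem:frozen} shows that replacing $(\pa_t+\pa_\xi p\cdot\pa_x)\Pi$ by $\Pi'$ produces a harmless error. So the operator in \eqref{M1}, with $\Op(m)$ in place of $M$, agrees up to $O(\cB)$ with $\Op(\sigma)$, where
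\[
\sigma=\Big[(\pa_tG+\pa_\xi p\cdot\pa_xG)\Pi+G\Pi'+\tfrac12(\pa_x\cdot\pa_\xi p)G\Pi-\pa_{\xi_k}(\xi_jG\Pi)\pa_{x_k}A^j\Big]\Pi_0 .
\]
We have $\sigma=\sigma\Pi+\sigma\Pi^-$. By \eqref{proj} and \eqref{cdef},
\[
\sigma\Pi=(\cH G-Gc)\Pi,\qquad\sigma\Pi^-=\big[G\Pi'-\pa_{\xi_k}(\xi_jG\Pi)\pa_{x_k}A^j\big]\Pi^- .
\]
The first of these is harmless, by Proposition \ref{prop:G}. To remove the second, put
\[
m_1=\frac{i\,\sigma\Pi^-}{2|\xi|_u},\qquad M=\Op(m+m_1).
\]
The symbol $m_1$ is linear in $\nabla u$ and contains no $(t,x)$ derivatives of $G$. Therefore $[m_1]\les K^{-1}$ and $[\pa m_1]\les K^{-1}\lambda^{C\delta}\cB$. By Lemma \ref{lem:calc}, its contribution to \eqref{M1} is, up to $O(\cB)$, the operator with symbol
\[
ipm_1-im_1a\Pi_0=i(p_+-p_-)m_1=-\sigma\Pi^- .
\]
This proves \eqref{M1}. The properties in (1) are clear from the construction.

Let $\varphi_\lambda$ be the symbol of $P_\lambda$. Since $G$ is invertible on its support, Lemma \ref{lem:calc} gives
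\[
\Op(\varphi_\lambda G^{-1})M=\Op(\varphi_\lambda\Pi)+O(K^{-1}).
\]
For real $y$, the function $\Op(\varphi_\lambda\Pi^-)y$ is the complex conjugate of $\Op(\varphi_\lambda\Pi)y$. If $y$ is also divergence free, their sum is $P_\lambda y$. This proves \eqref{M2}.
\end{proof}

\section{Step 3: The normal form and the energy estimate}\label{sec:nf}

Let $U,V,w,r$ be as in Proposition \ref{prop:en}. We call a term \emph{admissible} if its $L^2$ norm is $O(\lambda^{-r-\delta}\cB\en)$. Put
\[
T_1=S_{\lambda K}-S_\mu,\qquad T_2=S_{4\lambda K}-S_\mu,\qquad y=T_1w,\qquad z=T_2\big(U-\tfrac12w\big).
\]
These fields are divergence free, and
\begin{equation}\label{yz}
\|y\|_{L^2}\les K^3\lambda^{-r}\en,\qquad\|y\|_{L^\infty}+\|z\|_{L^\infty}\les K\min(\lambda^{-\alpha},\lambda^{\delta-1}\cB).
\end{equation}

\subsection{Reduction to a quadratic term}

\begin{lemma}\label{lem:para}
Let $P,P'$ be multipliers at frequency $\lambda$, such that the symbol of $P'$ equals $1$ on a neighborhood of width $\sim\lambda$ of the support of the symbol of $P$. Let $\tilde w=P'w$. Then the following term is admissible:
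\[
P\Big(\pa_tw+\pa_j\big(A^j(u)\tilde w\big)+\pa_j\big(Q^j(u)(z,y)\big)\Big).
\]
\end{lemma}

\begin{proof}
Let $w^\sharp=w-S_\mu w$. Then
\[
f^j(U)-f^j(V)=\big[f^j(V+S_\mu w)-f^j(V)\big]+\bar A^j(1-S_{\lambda K})w+\bar A^jy,\qquad\bar A^j=\int_0^1A^j(U-\tau w^\sharp)\,d\tau .
\]
We apply $P\pa_j$ to each of the three terms.

If $V=0$, the first term is $f^j(u)$. For every $k$ we have $\|P\pa_jf^j(u)\|_{L^2}\les_k\lambda K^{-k}\|U\|_{L^2}$, so the result is admissible when $r\ge1$. If $r=-\frac12$, the first term is $S_\mu w$ times a matrix with $C^{1-\delta}$ norm $O(\cB)$. Only frequencies $\gtrsim\lambda$ of this matrix contribute. We get the admissible bound $\lambda^\delta\mu^{1/2}\cB\en$.

In the second term, a piece of $w$ of frequency $\nu\gtrsim\lambda K$ interacts only with frequencies $\sim\nu$ of $\bar A^j$. Since $\|\bar A^j\|_{C^{1-\delta}}\les\cB$, we get the admissible bound
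\[
\lambda\sum_{\nu\gtrsim\lambda K}\nu^{\delta-1-r}\cB\en\les K^{-1/4}\lambda^{\delta-r}\cB\en .
\]

For the third term, Taylor's formula gives
\[
\bar A^j=A^j(u)+Q^j(u)(z^\sharp,\cdot)+O(\mu^{\delta-1-\alpha}\cB),\qquad z^\sharp=(1-S_\mu)\big(U-\tfrac12w\big).
\]
The remainder contributes $O(K^5\lambda^{\delta-\alpha-r}\cB\en)$, which is admissible. The parts of $A^j(u)$ and $Q^j(u)$ with frequencies $\gtrsim\lambda$ are $O_k(K^{-k})$ in $L^\infty$ for every $k$. Up to admissible errors, we may therefore replace $y$ by $\tilde w$ in the linear term, and $z^\sharp$ by $z$ in the quadratic one.
\end{proof}

\begin{lemma}\label{lem:approx}
For $i=1,2$,
\[
\|(\pa_t+A^j(u)\pa_j)T_iU\|_{L^\infty}\les K^C\lambda^{-\alpha}\cB,\qquad\|(\pa_t+A^j(u)\pa_j)T_iw\|_{L^2}\les K^C\lambda^{-r}\cB\en .
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem:frozen}. For the second, write $T_i$ as the sum of the $O(\log K)$ nonzero multipliers $T_iP_\nu$. Apply Lemma \ref{lem:para} to each of them, with $\nu$ in place of $\lambda$, and let $u'$ be the corresponding background. By \eqref{yz}, the quadratic term is $O(K^C\lambda^{-r}\cB\en)$. The commutator of $T_iP_\nu\pa_j$ with $A^j(u')$ has norm $O(\|\nabla u'\|_{L^\infty})=O(K\cB)$. Finally, $\|u-u'\|_{L^\infty}\les K^C\lambda^{-1}\cB$, so $u'$ can be replaced by $u$.
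\end{proof}

\subsection{Removing the quadratic term}
Take $M,\Omega,P$ from Proposition \ref{prop:M}, and fix $P'$ and $\tilde w$ as in Lemma \ref{lem:para}.

\begin{proposition}\label{prop:nf}
There is a divergence free field $\mathfrak n$, Lipschitz in $t$ with values in $L^2$, such that $\|\mathfrak n\|_{L^2}\les\lambda^{-r-\delta}\en$ and the following term is admissible:
\[
M\Big(\pa_t\mathfrak n+\pa_j\big(A^j(u)\mathfrak n\big)-\pa_j\big(Q^j(u)(z,y)\big)\Big).
\]
\end{proposition}

\begin{proof}
We first work with a constant $\bar u$, in a fixed ball containing the values of $u$. Let $\eta,\zeta$ be the frequencies of $z,y$, and let $\xi=\eta+\zeta$. All bilinear symbols below are smoothly cut off to $\mu/2\le|\eta|,|\zeta|\le16\lambda K$, in a way that does not change their action on $z$ and $y$.

\smallskip
\noindent\textbf{The resonant set.} For signs $\iota=(\iota_0,\iota_1,\iota_2)$ let $\omega_0=\iota_0\hat\xi$, $\omega_1=\iota_1\hat\eta$, $\omega_2=\iota_2\hat\zeta$, and put
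\[
q_\iota=P(\xi)\,\Pi(\omega_0)\,\xi_jQ^j\big(\Pi(\omega_1)\,\cdot\,,\Pi(\omega_2)\,\cdot\,\big),\qquad
\Phi_\iota=\iota_0|\xi|_{\bar u}-\iota_1|\eta|_{\bar u}-\iota_2|\zeta|_{\bar u}.
\]
On divergence free fields, $P\pa_jQ^j(\bar u)(\cdot,\cdot)$ has the symbol $i\sum_\iota q_\iota$. By \eqref{null},
\begin{equation}\label{qnull}
q_\iota=0\quad\text{for all $\bar u$, whenever }\omega_0=\omega_1=\omega_2 .
\end{equation}
Let $e_k=\omega_k/|\omega_k|_{\bar u}$, and write $\xi=a_0e_0$, $\eta=a_1e_1$, $\zeta=a_2e_2$, so that $\Phi_\iota=a_0-a_1-a_2$. Squaring $a_2e_2=a_0e_0-a_1e_1$ gives
\[
|\Phi_\iota|\,|a_0-a_1+a_2|=|a_0a_1|\,|e_0-e_1|_{\bar u}^2.
\]
The same holds with the indices $1$ and $2$ exchanged. Hence
\begin{equation}\label{Phi}
|\Phi_\iota|\gtrsim\lambda K^{-2}\big(|\omega_1-\omega_0|^2+|\omega_2-\omega_0|^2\big).
\end{equation}
For a small $\theta>0$ let $\chi_\iota=\chi(\frac{\omega_1-\omega_0}\theta)\chi(\frac{\omega_2-\omega_0}\theta)$, which does not depend on $\bar u$. Let $\cN$ and $\cR$ be the bilinear operators with symbols $\sum_\iota(1-\chi_\iota)q_\iota/\Phi_\iota$ and $i\sum_\iota\chi_\iota q_\iota$. With $A^j=A^j(\bar u)$, the relations \eqref{proj} give
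\begin{equation}\label{homol}
A^j\pa_j\cN(z,y)-\cN(A^j\pa_jz,y)-\cN(z,A^j\pa_jy)=P\pa_jQ^j(\bar u)(z,y)-\cR(z,y).
\end{equation}
For a function $F(\bar u,t,x)$ we write $F^\circ(t,x)=F(u(t,x),t,x)$ and $F^*=\sup_{\bar u}(|F|+|\pa_{\bar u}F|)$.

\smallskip
\noindent\textbf{The nearly parallel part.} Decompose $\chi_\iota q_\iota$ by a partition of unity in $\omega_2$, subordinate to boundedly overlapping caps of radius $\theta$. The piece with center $\omega$ is supported where $\eta$ and $\zeta$ lie in a box with axis $\omega$, length $O(\lambda K)$ and width $O(\lambda K\theta)$. By \eqref{qnull}, the piece and its $\bar u$-derivatives vanish when $\eta$ and $\zeta$ both lie on the axis. After rescaling the box to unit size, their derivatives of order at most $7$ are therefore $O(K^C\lambda\theta)$. So their kernels have $L^1$ norm $O(K^C\lambda\theta)$.

This piece only sees the part of $y$ with $|\omega_2-\omega|\les\theta$, and its output has $|\omega_0-\omega|\les\theta$. Summing over the caps by almost orthogonality, we get
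\[
\|\pa_{\bar u}^\gamma\cR(z,y)\|_{L^2}\les K^{C_*}\lambda\theta\,\|z\|_{L^\infty}\|y\|_{L^2},\qquad|\gamma|\le4,
\]
with an absolute constant $C_*$. We now fix $\theta=K^{-C_*-5}$. The Sobolev inequality in $\bar u\in\R^6$ and \eqref{yz} give $\|\cR(z,y)^\circ\|_{L^2}\les K^{-1}\lambda^{\delta-r}\cB\en$. Thus $\cR(z,y)^\circ$ is admissible.

\smallskip
\noindent\textbf{The correction.} By \eqref{Phi} and the choice of $\theta$, the kernels of $\cN$ and $\pa_{\bar u}\cN$ are
\begin{equation}\label{kernel}
O\big(K^C\lambda^6(1+\lambda|x_1|+\lambda|x_2|)^{-10}\big).
\end{equation}
Write $F=\cN(z,y)$. By \eqref{yz}, $\|F^*\|_{L^2}\les K^C\lambda^{-\alpha-r}\en$. We define
\[
\mathfrak n=\Pi_0(D)P'F^\circ .
\]
This field is divergence free and satisfies the required bound.

For any family $F_1(\bar u,t,x)$ and any multiplier $P''$ at frequency $\lambda$, the mean value theorem gives
\begin{equation}\label{move}
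\|P''(F_1^\circ)-(P''F_1)^\circ\|_{L^2}\les\lambda^{-1}\|\nabla u\|_{L^\infty}\|F_1^*\|_{L^2}\les\lambda^{\delta-1}\cB\|F_1^*\|_{L^2}.
\end{equation}
Since $\Pi_0(D)P'F=F$, it follows that $M\pa_j(A^j(u)(\mathfrak n-F^\circ))$ is admissible. Also $M\pa_t\mathfrak n=M\pa_tF^\circ$. So we may replace $\mathfrak n$ by $F^\circ$ in the expression to be estimated.

In $\pa_tF^\circ+\pa_j(A^j(u)F^\circ)$, the terms in which a derivative falls on $u$ are $O(\lambda^\delta\cB F^*)$, and hence admissible. By \eqref{homol}, the other terms add up to
\[
\Big[P\pa_jQ^j(\bar u)(z,y)-\cR(z,y)+\cN(Lz,y)+\cN(z,Ly)\Big]^\circ,\qquad L=\pa_t+A^j(\bar u)\pa_j .
\]
By \eqref{move} and \eqref{yz}, the first term equals $P\pa_j(Q^j(u)(z,y))$ up to an admissible error. The second has already been treated.

In the last two terms, $z$ and $y$ are evaluated at points $x-x_k$, while $\bar u=u(t,x)$. We use
\[
|A^j(u(t,x))-A^j(u(t,x-x_k))|\les|x_k|\lambda^\delta\cB,
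\]
followed by Lemma \ref{lem:approx} and \eqref{kernel}. The error in the equation for $T_2U$ is placed in $L^\infty$ and paired with $y\in L^2$. The errors in the equations for $T_1w$ and $T_2w$ are placed in $L^2$ and paired with the $L^\infty$ norm of the other factor. By \eqref{yz}, the total is $O(K^C\lambda^{-\alpha-r}\cB\en)$, which is admissible. Since $MP=M$, the proof is complete.
\end{proof}

\subsection{Proof of Proposition \ref{prop:en}}
The field $\tilde w+\mathfrak n$ is divergence free. By \eqref{M1}, Lemma \ref{lem:para} and Proposition \ref{prop:nf},
\[
\big\|(\pa_t+i\Omega)M(\tilde w+\mathfrak n)\big\|_{L^2}\les\cB\big(\|\tilde w\|_{L^2}+\lambda^{-r-\delta}\en\big).
\]
As $\Omega$ is self-adjoint, the right side bounds the time derivative of $\|M(\tilde w+\mathfrak n)\|_{L^2}$. Integrate in time, apply \eqref{M2} to $\tilde w$, and use the bound for $\mathfrak n$. This gives \eqref{enloc}.

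Multiply \eqref{enloc} by $\lambda^r$ and take the $\ell^2$ norm over $\lambda\ge\lambda_0$. For $\lambda<\lambda_0$ use instead
\[
\|\pa_tP_\lambda w\|_{L^2}\les_{\lambda_0}\sum_j\|f^j(U)-f^j(V)\|_{H^{-1/2}}\les\cB\en,
\]
which holds because multiplication by $C^{1-\delta}$ functions is bounded on $H^{-1/2}$. We obtain
\[
\en(t)\les\en(0)+\lambda_0^{-\delta}\en(t)+c(\lambda_0)\int_0^t\cB\en .
\]
The function $\en$ is bounded by assumption. We increase $\lambda_0$ to absorb the second term, and Gronwall's inequality gives \eqref{en}.\qed

\section{Step 4: The H\"older bound}

We use the following form of \cite[Theorem 1.1]{ST}. The unknown may be vector valued as long as the principal part is scalar; see \cite[Section 1.2]{AIT}.

\begin{theorem}[Smith--Tataru]\label{thm:ST}
Consider \eqref{wave} on $\R^{1+3}$, with an unknown $\psi$. Assume that $g^{00}=-1$, that $g$ is uniformly Lorentzian, and that $g$ and $q$ are bounded with all their derivatives. Given $\sigma>2$ and $R>0$, there are $T_0,c>0$ with the following property. Smooth, compactly supported data of norm $\rho\le R$ in $H^\sigma\times H^{\sigma-1}$ have a smooth solution on $[0,T_0]$, and
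\[
\|\pa\psi\|_{L^2L^\infty}\le c,\qquad\|\nabla\psi\|_{L^2L^\infty}\le c\rho .
\]
\end{theorem}

The bound linear in $\rho$ follows from the Strichartz estimates for the linear equation with metric $g(\psi)$, which are part of the cited theorem. Indeed, by the first bound and the usual energy estimate, the right side of \eqref{wave} is $O(\rho)$ in $L^1H^{\sigma-1}$, and Duhamel's formula applies.

\begin{proposition}\label{prop:str}
Let $\delta=\delta(\frac14)$ and $T\le1$. Every solution $U\in L^\infty([0,T];H^{2-\varepsilon})$ satisfies $\|U\|_{L^2C^{1-\delta}}\les1$. Here and in the proof, implicit constants depend only on $\|U\|_{L^\infty H^{2-\varepsilon}}$.
\end{proposition}

\begin{proof}
Fix a dyadic $\lambda$ and a time $t_0$, and put $\ell=\lambda^{-8\varepsilon}$. Let $V$ be the smooth solution with $V(t_0)=S_{\lambda^2}U(t_0)$. Then $\|V(t_0)\|_{H^{2+\varepsilon}}\les\lambda^{4\varepsilon}$. The rescaled solution $W(t,x)=V(t_0+\ell t,\ell x)$ has data $W_0$ with
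\[
\|W_0\|_{L^\infty}+\|W_0\|_{\dot H^{2+\varepsilon}}\les1,\qquad\|W_0\|_{L^2}\les\ell^{-3/2}.
\]
For $k\in\mathbb Z^3$ let $\psi_{k,0}=\varphi(\frac{x-k}2)W_0$ and $\psi_{k,1}=-\pa_jf^j(\psi_{k,0})$. The norms $\rho_k$ of these pairs in $H^{2+\varepsilon}\times H^{1+\varepsilon}$ satisfy
\[
\sup_k\rho_k\les1,\qquad\sum_k\rho_k^2\les\ell^{-3}.
\]
Compose the coefficients of \eqref{wave} with a smooth, compactly supported map of $\R^6$ which is the identity on a fixed ball of radius at least $\|W_0\|_{L^\infty}+1$. Theorem \ref{thm:ST} gives solutions $\psi_k$ of the modified system on an interval $[0,T_0]$. We decrease $T_0\le1$, independently of $\lambda$ and $k$, so that the $\psi_k$ stay in this ball. They then solve \eqref{wave} itself.

By finite speed of propagation, $W=\psi_k$ on $\{|x-k|\le1\}$ for as long as $W$ exists and $t\le T_0$. These balls cover $\R^3$. Hence $W$ is bounded and $\|\nabla W\|_{L^2L^\infty}^2\les\sum_k\rho_k^2$. In particular, $W$ exists on all of $[0,T_0]$.

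Scale back and restrict to $I=[t_0,t_0+T_0\ell^4]\cap[0,T]$. We get
\[
\|\nabla V\|_{L^2(I;L^\infty)}\les\ell^{-2},\qquad\|\nabla V\|_{L^1(I;L^\infty)}\les1 .
\]
By Lemma \ref{lem:ws}, $\|U-V\|_{L^\infty(I;L^2)}\les\lambda^{-2(2-\varepsilon)}\le\lambda^{-3}$. For $\lambda\ge2$, Bernstein's inequality now gives
\[
\|P_\lambda U\|_{L^2(I;L^\infty)}\les\lambda^{-1}\ell^{-2}+\lambda^{3/2}\lambda^{-3}\les\lambda^{-1}\ell^{-2}.
\]
Since $O(\ell^{-4})$ such intervals cover $[0,T]$, we obtain
\[
\|P_\lambda U\|_{L^2([0,T];L^\infty)}\les\lambda^{-1}\ell^{-4}=\lambda^{-1+32\varepsilon}.
\]
As $32\varepsilon<\delta$, we can multiply by $\lambda^{1-\delta}$ and sum over $\lambda$.
\end{proof}

\section{Proofs of Theorems \ref{thm:ex}--\ref{thm:break}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:un}]
Take $\alpha=\frac14$, so that $H^{2-\varepsilon}\subset C^\alpha$. Proposition \ref{prop:str}, applied on intervals of length at most $1$, bounds $\cB$ in $L^2(0,T)$. The claim is then \eqref{en} with $r=-\frac12$.
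\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:break}]
By \eqref{en} with $V=0$ and $r=3$, the solution is bounded in $H^3\subset W^{1,\infty}$ on $[0,T_*)$. It therefore extends. For the last assertion, note that $\|U\|_{C^{1-\delta}}\les1+\|\nabla U\|_{L^\infty}^{1-\delta}$ and $(1-\delta)(1+\delta)<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Take $\alpha=\frac14$.

\smallskip
\noindent\textbf{Uniform lifespan of smooth solutions.} Choose $\cA_0$ so that $\|U_0\|_{C^{1/4}}\le\cA_0-1$ whenever $\|U_0\|_{H^s}\le R$. Let $c_1\ge1$ be the constant in \eqref{en} for $\cA\le\cA_0$. Suppose that a smooth solution with such data satisfies, on an interval $[0,T']$ with $T'\le T\le1$,
\begin{equation}\label{boot}
\|U(t)\|_{C^{1/4}}\le\cA_0,\qquad\|U(t)\|_{H^s}\le4c_1R .
\end{equation}
By Proposition \ref{prop:str}, $\int_0^{T'}\cB\les_RT^{1/2}$. For small $T=T(s,R)$, estimate \eqref{en} then gives $\|U(t)\|_{H^s}\le2c_1\|U_0\|_{H^s}$.

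Next, $\|U(t)-U_0\|_{L^2}\les_Rt$ by \eqref{cons}. Since $s>\frac74$ and $H^{7/4}\subset C^{1/4}$, interpolation gives $\|U(t)-U_0\|_{C^{1/4}}\le\frac12$ for small $T$. So both inequalities in \eqref{boot} improve. By continuity, they hold as long as the solution exists and $t\le T$. By Theorem \ref{thm:break}, it exists on all of $[0,T]$.

\smallskip
\noindent\textbf{High frequency tails.} Let $U$ be any solution satisfying \eqref{boot} on $[0,T]$. For $\Lambda\ge1$ put
\[
\en_\Lambda(t)^2=\sum_\lambda\min\big(1,(\lambda/\Lambda)^\delta\big)\,\lambda^{2s}\|P_\lambda U(t)\|_{L^2}^2 .
\]
The weights at comparable frequencies are comparable. We use \eqref{enloc} for $\lambda\ge\lambda_0$ and \eqref{boot} for $\lambda<\lambda_0$, and obtain
\[
\en_\Lambda(t)\les_R\en_\Lambda(0)+\Lambda^{-\delta/2}+\int_0^t\cB\,\en_\Lambda .
\]
Therefore
\begin{equation}\label{tail}
\|(1-S_\Lambda)U\|_{L^\infty H^s}\les_R\en_\Lambda(0)+\Lambda^{-\delta/2}.
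\end{equation}
The right side tends to $0$ as $\Lambda\to\infty$, uniformly for $U(0)$ in a compact subset of $H^s$.

\smallskip
\noindent\textbf{Passage to the limit.} Let $U^k$ be solutions satisfying \eqref{boot} whose data converge in $H^s$. By Theorem \ref{thm:un}, they form a Cauchy sequence in $L^\infty H^{-1/2}$. By \eqref{tail}, they form a Cauchy sequence in $L^\infty H^s$.

Apply this first to the smooth solutions whose data are the truncations of $U_0$ to $\{|\xi|\le k\}$. Their limit is a solution in $C([0,T];H^s)$ with initial value $U_0$. It satisfies \eqref{boot} and the asserted bound. Applying the same observation to the solutions so constructed, for an arbitrary convergent sequence of data, proves continuous dependence.
\end{proof}

\appendix
\section{Pseudodifferential estimates}

We use the quantization $\Op(b)y(x)=(2\pi)^{-3}\int e^{ix\cdot\xi}b(x,\xi)\hat y(\xi)\,d\xi$ for matrix symbols. Norms of operators are taken on $L^2$.

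\begin{lemma}\label{lem:calc}
There is an absolute integer $N_0$ with the following property. For $1\le\mu\le\lambda$ and $K=\lambda/\mu$, define
\[
[b]=\max_{|\beta|+|\gamma|\le N_0}\ \sup_{x,\xi}\ \mu^{-|\beta|}\lambda^{|\gamma|}|\pa_x^\beta\pa_\xi^\gamma b| .
\]
Then, with absolute implicit constants,
\begin{align}
\|\Op(b)\|&\les\sup|b|+K^{-1/2}[b],\label{CV}\\
\|\Op(b_1)\Op(b_2)-\Op(b_1b_2)\|&\les[\pa_\xi b_1][\pa_xb_2],\notag\\
\|\Op(b_1)\Op(b_2)-\Op(b_1b_2-i\pa_\xi b_1\cdot\pa_xb_2)\|&\les[\pa_\xi^2b_1][\pa_x^2b_2],\notag\\
\|\Op(b)^*-\Op(b^*-i\pa_x\cdot\pa_\xi b^*)\|&\les[\pa_x^2\pa_\xi^2b].\notag
\end{align}
\end{lemma}

\begin{proof}
Conjugation by a dilation replaces $b(x,\xi)$ with $b(x/\sqrt{\lambda\mu},\sqrt{\lambda\mu}\,\xi)$. The derivatives of the new symbol of orders $1$ to $N_0$ are at most $K^{-1/2}[b]$. So \eqref{CV} is the Calder\'on--Vaillancourt theorem \cite{CV}.

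The remainder of order $n$ in the composition formula has the symbol \cite[Chapter 2]{Ku}
\[
\sum_{|\gamma|=n}\frac n{(2\pi)^3\gamma!}\int_0^1(1-\tau)^{n-1}\iint e^{-ix'\cdot\eta}\,\pa_\xi^\gamma b_1(x,\xi+\tau\eta)\,D_x^\gamma b_2(x+x',\xi)\,dx'\,d\eta\,d\tau .
\]
For the adjoint, the product of the two symbols is replaced by $\pa_\xi^\gamma D_x^\gamma b^*(x+x',\xi+\tau\eta)$. After the same dilation, integration by parts in $x'$ and $\eta$ bounds any fixed number of derivatives of these oscillatory integrals by finitely many derivatives of their amplitudes. A second application of \cite{CV} gives the other three estimates.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, Invent. Math. 235 (2024); arXiv:2110.15296.
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
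\bibitem{Bo} G. Boillat, \emph{Nonlinear electrodynamics: Lagrangians and equations of motion}, J. Math. Phys. 11 (1970).
\bibitem{BI} M. Born and L. Infeld, \emph{Foundations of the new field theory}, Proc. Roy. Soc. London A 144 (1934).
\bibitem{Br} Y. Brenier, \emph{Hydrodynamic structure of the augmented Born--Infeld equations}, Arch. Ration. Mech. Anal. 172 (2004).
\bibitem{BY} Y. Brenier and W.-A. Yong, \emph{Derivation of particle, string, and membrane motions from the Born--Infeld electromagnetism}, J. Math. Phys. 46 (2005).
\bibitem{CV} A. P. Calder\'on and R. Vaillancourt, \emph{On the boundedness of pseudo-differential operators}, J. Math. Soc. Japan 23 (1971).
\bibitem{CH} D. Chae and H. Huh, \emph{Global existence for small initial data in the Born--Infeld equations}, J. Math. Phys. 44 (2003).
\bibitem{Da} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979).
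\bibitem{KR} S. Klainerman and I. Rodnianski, \emph{Improved local well-posedness for quasilinear wave equations in dimension three}, Duke Math. J. 117 (2003).
\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015).
\bibitem{Ku} H. Kumano-go, \emph{Pseudo-differential operators}, MIT Press, 1981.
\bibitem{Li} H. Lindblad, \emph{Counterexamples to local existence for quasilinear wave equations}, Math. Res. Lett. 5 (1998).
\bibitem{MR} G. Moschidis and I. Rodnianski, \emph{On well-posedness for the timelike minimal surface equation}, arXiv:2504.01244.
\bibitem{SS} R. Schippa and R. Schnaubelt, \emph{Strichartz estimates for Maxwell equations in media: the fully anisotropic case}, arXiv:2211.16130.
\bibitem{Se} D. Serre, \emph{Hyperbolicity of the nonlinear models of Maxwell's equations}, Arch. Ration. Mech. Anal. 172 (2004).
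\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{ST} H. F. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005), 291--366.
\bibitem{Sp} J. Speck, \emph{The nonlinear stability of the trivial solution to the Maxwell--Born--Infeld system}, J. Math. Phys. 53 (2012).
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation}, Amer. J. Math. 122 (2000).
\bibitem{TaICM} D. Tataru, \emph{Nonlinear wave equations}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol. III.
\end{thebibliography}

\end{document}
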